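# Existence of invariant tori of positive measure in the truncated three dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Euler equations on the cubic three-torus, truncated to wavenumbers at most $K$, have a set of invariant tori of positive Lebesgue measure for every sufficiently large $K$. The tori lie near shear flows. They have positive microcanonical measure on almost every level set of energy $E$ and helicity $H$ with $|H|<2E$. Hence the ergodic hypothesis behind the absolute equilibria of Lee and Kraichnan is false. The linear frequencies at a shear flow are identically resonant, and the system has no external parameter. We overcome this degeneracy by showing that the nonlinear frequency shifts are linearly independent.

## I. Introduction

Keeping only the Fourier modes of wavenumber at most $K$ turns the Euler equations into a quadratic system of ordinary differential equations. Lee [1] observed that this system preserves volume and, assuming ergodicity, predicted equipartition of energy. Kraichnan [2] extended the prediction to include helicity. These absolute equilibria agree with simulations [3] and are a standard model for the large scales of turbulence; see the review [4]. To our knowledge, the underlying ergodic hypothesis has been neither proved nor disproved for large cutoffs.

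Several related results are known. Hald [5] found additional integrals for special sets of two dimensional modes. Shebalin [6] studied broken ergodicity in truncated models by statistical arguments and simulation. Van Kan, Alexakis and Brachet [7] describe two dimensional level sets that are disconnected. For the untruncated three dimensional equations, Khesin, Kuksin and Peralta-Salas [8] proved non-mixing by KAM theory. Their proof rests on the transport of vorticity, which truncation destroys. Quasi-periodic solutions of the untruncated equations are constructed in [9] with forcing and in [10] without it. These results give no exceptional set of positive measure for large three dimensional truncations. We construct such a set, with every Fourier mode allowed to be excited.

We use KAM theory for reversible systems [11, 12] near shear flows, with a nondegeneracy condition of Rüssmann type [13]. Two difficulties arise. The first is that the blocks of the linearized operator have zero trace, so the linear frequencies satisfy integer relations at every shear flow, much as in Herman's resonance in the planetary problem [14]. Some angles are therefore slow. We compensate by a finite sequence of transformations before the KAM iteration. Versions of this device are due to Arnold [15], Han, Li and Yi [16] and, for non-symplectic maps, Vaidya and Mezić [17].

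The second and main difficulty is to verify nondegeneracy for about $K^3$ frequencies and every large $K$. We continue the frequency shifts to complex shear flows. There we use the high harmonics of the shear to make a single triad resonant. The resulting pole cannot cancel, and this rules out all linear relations.

Section II states the theorem and Section III proves it. Section IV draws the consequences for absolute equilibrium, and Section V lists what remains open.

## II. Formulation of the theorem

Let $V_K$ be the space of real, divergence-free, zero-mean vector fields on $(\mathbb R/2\pi\mathbb Z)^3$ whose wavevectors have length at most $K$. Let $\Pi$ be the orthogonal projection onto $V_K$. Consider
$$\dot u=-\Pi(u\cdot\nabla u),\qquad u\in V_K. \tag{1}$$
The flow preserves Lebesgue measure, the energy $E=\frac12\int|u|^2$ and the helicity $H=\int u\cdot\operatorname{curl}u$.

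Put $h=H/2E$. The critical points of $h$ are eigenfields of curl, and there $|h|\ge1$. So each level set with $E>0$ and $|h|<1$ is a compact manifold. It carries the invariant microcanonical probability measure $\mathsf m_{E,h}$, obtained by conditioning Lebesgue measure. Put $N=\lfloor K\rfloor$ and $n_*=\frac12\dim V_K-2N$.

**Theorem 1.** *There is $K_0$ such that, for every real $K\ge K_0$, system (1) has a measurable invariant cone $\mathcal K\subset V_K$ with the following properties.*

*(a) $\mathcal K$ is a union of real analytic invariant $n_*$-tori carrying Diophantine linear flows.*

*(b) At every point of $\mathcal K$, the wavevectors $(0,0,\pm1)$ carry more than nine tenths of the energy.*

*(c) For almost every $h\in(-1,1)$ and every $E>0$, we have $\mathsf m_{E,h}(\mathcal K)>0$. In particular $\mathcal K$ has positive Lebesgue measure.*

## III. Proof of the theorem

We first study the linearization (A), compute the frequency shifts (B) and prove their independence (C). We then apply a finite (D) and an infinite (E) sequence of coordinate transformations. Throughout, $K$ is large, and *generic* means outside a proper algebraic or analytic subset.

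### A. Linearization at a shear flow

Write points as $(x,z)\in\mathbb T^2\times\mathbb T$ and velocities as $u=(u_h,w)$. For plane vectors put $a^\perp=(-a_2,a_1)$ and $a\times b=a^\perp\cdot b$. A *profile* is a function $f=\sum_{0<|d|\le N}f_de^{idz}$. The shear flows $(U(z),0)$, where $U$ is a pair of real profiles, form a $4N$-dimensional space of equilibria. They are fixed by the involution
$$(\mathcal Ru)(x,z)=(u_h(-x,z),-w(-x,z)),$$
which reverses time in (1).

Let $D=\{k\in\mathbb Z^2:0<|k|\le K\}$, $\rho(k)=K^2-|k|^2$ and $n_k=\lfloor\sqrt{\rho(k)}\rfloor$. The *column* $k\in D$ consists of the wavevectors $(k,m)$ with *sites* $|m|\le n_k$. It is *flat* if $n_k=0$. With $s=|k|^2$, we use at each site the coordinates
$$q=(s+m^2)w,\qquad \eta=k\times u_h,\qquad\text{so that}\quad u_h=(-mwk+\eta k^\perp)/s .$$
The linearization at $U$ acts on column $k$ as $-iL_k$, where $f=U\cdot k$ and
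$$L_k=\begin{pmatrix}R_k&0\\ C_k&T_k\end{pmatrix},\qquad
\begin{aligned}(T_k)_{mm'}&=f_{m-m'},\\ (R_k)_{mm'}&=f_{m-m'}\Big(1-\frac{(m-m')^2}{s+m'^2}\Big),\\ (C_k)_{mm'}&=\frac{(m-m')(k\times U)_{m-m'}}{s+m'^2}.\end{aligned}\tag{2}$$
These are the truncated Rayleigh and Squire equations. We have $L_{-k}=-L_k$, and $L_k=0$ for flat $k$. The spectrum of $L_k$ depends only on $f$, and is unchanged when $f$ is translated in $z$.

**Lemma 2.** *Let $n=n_k\ge1$.*

*(a) If $s>1$, then $T_k$ and $R_k$ each have simple real spectrum for real $f$ near $2\cos z$. If $s=1$, the same holds near*
$$f_*=2\cos z+2t(\cos2z+c\cos3z),\qquad 0<t\ll c\ll1 .$$

*(b) The polynomial $\det(\lambda-T_k)$ is irreducible in $(\lambda,f)$. For generic $f$ of degree $j_k$, the matrix $L_k$ has simple spectrum. Here $j_k=3$ if $s\in\{1,4\}$, and $j_k=2$ otherwise.*

*(c) If $s>4$, neither $\det T_k$ nor $\det R_k$ vanishes identically.*

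**Proof.** (a) For real $f$ both spectra are invariant under conjugation, so simple real eigenvalues stay real under perturbation. At $f=2\cos z$, the matrix $T_k$ is a Jacobi matrix, and $R_k$ is similar to one if $s>1$.

Let $s=1$. For even $f$, the matrix $R_k$ preserves odd and even vectors. At $t=0$, its odd part is a tridiagonal matrix $A$ on the sites $1,\dots,n$, similar to a Jacobi matrix. Its even part is $(v_0,v)\mapsto(v_1,Av)$.

Let $v,\psi$ be right and left eigenvectors of $A$ for $\lambda$, with $\psi v=1$. Then $\psi_1v_1>0$ and $\psi_2=2\lambda\psi_1$. If $\lambda\ne0$, the even part has eigenvectors $(v_1/\lambda,v)$ and $(0,\psi)$. To first order in $t$, the even and odd eigenvalues near $\lambda$ differ by
$$t\big(-2\psi_1v_1-3\psi_2v_1/\lambda+O(c)\big)=t\big(-8\psi_1v_1+O(c)\big)\neq0 .$$
If $\lambda=0$, then $\psi_2=0$ and $\psi_3=-\psi_1$, and the even part has a Jordan block of size two. This block splits into eigenvalues with squares $8ct\psi_1v_1+o(t)$. They are real and differ from the odd eigenvalue, which is $O(t)$. If $A$ is invertible, zero is already a simple eigenvalue.

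(b) Take $f_1=1$, leave $f_{-1},f_{-2}$ free, and set the other coefficients to zero. The Toeplitz characteristic polynomials of size $p$ satisfy
$$P_p=\lambda P_{p-1}-f_{-1}P_{p-2}-f_{-2}P_{p-3}.$$
So $P_p$ is the complete symmetric polynomial of degree $p$ in three variables $t_1,t_2,t_3$ with elementary symmetric functions $\lambda,f_{-1},-f_{-2}$.

Its irreducibility is known (see [18]) and has a short proof. It is the divided difference of $t^{p+2}$ at $t_1,t_2,t_3$. At a singular zero, every $t_i$ is therefore a multiple root of one trinomial $t^{p+2}-at-b$. Such a trinomial has at most one multiple root. Thus $t_1=t_2=t_3$, and then all three vanish. The projective curve is smooth, hence irreducible. Since $\det(\lambda-T_k)$ is monic in $\lambda$, it is irreducible on the full family too.

On the restricted family, $\det(\lambda-R_k)$ has a different coefficient of $\lambda^{2n-1}f_{-1}$. So the two characteristic polynomials are coprime. Together with (a), this proves (b).

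(c) The monomial $f_1^{n+1}f_{-1}^{n-1}f_{-2}$ arises exactly from the permutations made of one 3-cycle and $n-1$ transpositions, each on consecutive sites. They all have the same sign and positive weights. ∎

We choose one column from each pair $\pm k$, using a fixed half-plane. A *driver* is a chosen column $b$ that is primitive and has $20\le n_b\le K/5$. Then $|b|^2>0.9K^2$, so $\pm b$ are the only columns parallel to $b$.

For a driver $b$, let $g=U\cdot b$. Let $\mu$ be the largest eigenvalue of $T_b(g)$, with real normalized eigenfunction $\varphi(z)$. For every amplitude $A$,
$$u=\big(U+2A\varphi(z)\cos(b\cdot x-\mu t)\,b^\perp,\;0\big)\tag{3}$$
is an exact solution of (1), because the wave does not advect itself.

This wave couples column $k$ to column $k'=k+b$ through the operator
$$B(b,\varphi)u=\Pi\big[y\varphi u+\big((b\cdot u_h)\varphi-iw\,\partial_z\varphi\big)b^\perp\big],\qquad y=b\times k .\tag{4}$$
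For $\varphi=e^{ipz}$, an input at site $m$ gives an output at site $m'=m+p$. With $s'=|k'|^2$, the output is
$$q'=y\big[s'w-m'(2b\cdot u_h+(p-m)w)\big],\qquad \eta'=y\,k'\times u_h+(k'\cdot b)(b\cdot u_h+pw).\tag{5}$$
When $w=0$, this reduces to
$$q'=2y^2m'\eta/s,\qquad \eta'=y(s-|b|^2)\eta/s .\tag{6}$$
We write $B_+=B(b,\varphi)$ and $B_-=-B(-b,\varphi)$. The next lemma supplies drivers.

**Lemma 3.** *Let $v\in\mathbb Z^2$ with $|v|\le K$, and let $a$ be odd with $|a|\le2K$ and $a+v_1\ne0$. Every interval of length $K^{1/4}$ contains an integer $t$ such that $(a,t)$ and $(a,t)+v$ are primitive. In particular, every point of the disc of radius $K$ is within $K^{1/3}$ of a primitive $b$ with $b+v$ primitive.*

**Proof.** Let $j=o(\log K)$ be the number of primes dividing $a(a+v_1)$. We must avoid at most two residues modulo each of them, and at most one modulo 2. Inclusion–exclusion leaves at least $3^{-j}K^{1/4}-3^j>0$ values of $t$. ∎

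### B. First coordinate transformation

We consider real $U$ for which all $T_k$ and $R_k$ with $n_k\ge1$ have simple real spectrum. For each driver we also require $U\cdot b\in\mathcal G_b$. Here $\mathcal G_b$ is a connected neighborhood of the nonzero real profiles of degree one, on which $T_b$ and $R_b$ have simple real spectrum.

Near a generic such $U$, each non-flat $L_k$ has distinct eigenvalues $\omega_\alpha$. Choose right and left eigenvectors $u_\alpha,\psi_\alpha$ with $\psi_\alpha u_\alpha=1$. We take $u_\alpha$ with real horizontal velocity and imaginary vertical velocity as functions of $z$, and take bases of the same kind in flat columns.

The chosen columns now give complex amplitudes $\zeta_\alpha$, $1\le\alpha\le n_*$, in which $\mathcal R$ is $(U,\zeta)\mapsto(U,\bar\zeta)$. The conjugate mode $\bar\alpha$ lies in the opposite column and has frequency $-\omega_\alpha$. We denote the modes (3) by $\delta$, and call all modes other than the $\delta$ and $\bar\delta$ *passive*. Give weight 1 to $\zeta_\delta,\bar\zeta_\delta$ and weight 3 to passive amplitudes. Write $O_j$ for terms of weight at least $j$.

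**Lemma 4.** *Near a generic such $U$ there is an analytic change of coordinates, equal to the identity up to $O(|\zeta|^2)$ and commuting with $\mathcal R$, after which $\dot U=O_6$ and*
$$\begin{aligned}
\dot\zeta_\alpha&=-i\Big(\omega_\alpha+\sum_\delta\beta_{\alpha\delta}|\zeta_\delta|^2\Big)\zeta_\alpha+\begin{cases}O_5&\alpha\text{ a driver mode},\\O_6&\alpha\text{ passive, not flat},\end{cases}\\
\dot\zeta_l&=-i\sum_\delta|\zeta_\delta|^2M_{l\delta}\,\zeta_l+O_6\qquad(l\text{ flat},\ \zeta_l\in\mathbb C^2).
\end{aligned}\tag{7}$$
*The coefficients are real. Define on column $k$*
$$\mathcal M_{k\delta}(\omega)=B_-(\omega+\mu-L_{k+b})^{-1}B_++B_+(\omega-\mu-L_{k-b})^{-1}B_-,\tag{8}$$
*omitting terms with $k\pm b\notin D$. Then $\beta_{\alpha\delta}=\psi_\alpha\mathcal M_{k\delta}(\omega_\alpha)u_\alpha$ for $\alpha$ in column $k$, and $M_{l\delta}=\mathcal M_{l\delta}(0)$.*

**Proof.** We first determine the resonances with at most two passive modes $\alpha_i$, lying in columns $k_i$. Suppose integers $p_\delta$ satisfy
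$$\sum p_\delta b_\delta+\sum k_i=0,\qquad \sum p_\delta\mu_\delta+\sum\omega_{\alpha_i}\equiv0\quad\text{in }U.\tag{9}$$
We claim that all $p_\delta$ vanish.

Group the second sum by directions, as $\sum_eF_e(U\cdot e)$ with pairwise nonparallel $e$. Fix $e$. For each $e'\ne e$, differentiate once along $e'^\perp$ times an arbitrary profile. This shows that $F_e$ is a polynomial. It is homogeneous of degree one and invariant under translation in $z$, so it is zero.

Thus $p_\delta\mu_\delta$ is a sum of at most two passive frequencies from the columns $\pm b_\delta$. Continue this identity in $\mathcal G_b$ to $g=2\cos z+2t\cos2z$ with small $t>0$. There $T_b$ is a primitive nonnegative matrix, $0\le R_b\le T_b$ entrywise, and $R_b\neq T_b$. By the Perron–Frobenius theorem, $\mu$ exceeds the modulus of every other eigenvalue of $L_b$.

So $p_\delta\ne0$ forces $|p_\delta|=1$ and two passive modes in the columns $\pm b_\delta$. All other $p_{\delta'}$ then vanish. The first sum in (9) becomes an odd multiple of $b_\delta$, a contradiction. This proves the claim. It follows that the passive modes in (9) are absent, or conjugate, or in opposite flat columns.

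Now apply Poincaré–Dulac normalization through degree five in $(\zeta,\bar\zeta)$, removing every monomial whose divisor is not identically zero. Differentiating the frequencies in $U$ only produces terms of higher degree. The transformations commute with $\mathcal R$ and with horizontal translations.

By reversibility all coefficients of the vector field are imaginary. Since $\dot U$ is real, its terms depending only on the $|\zeta_\delta|^2$ vanish. The description of (9) now gives (7).

To identify the coefficients, note that (3) is exact. Hence the vector field has no nonlinear monomial in $\zeta_\delta,\bar\zeta_\delta$ alone, and the transformation fixes these waves. It therefore conjugates the linearizations at them in the frame moving with the wave.

For $k\ne\pm b$, the linearization on the columns $k+jb$ is, up to a scalar term, $-i$ times
$$\operatorname{diag}(L_{k+jb}-j\mu)+A(B_++B_-).$$
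By the claim, the diagonal blocks have disjoint spectra for generic $U$. Comparing second order perturbation theory in $A$ with (7) gives (8).

On the columns $0,\pm b$, the $b^\perp$ component of the velocity is a passive scalar. There the linearization is block triangular, with diagonal blocks independent of $A$. The frequency of (3) is also independent of $A$. So $\beta_{\alpha\delta}=0$ in column $b$, in agreement with (8). ∎

Next we make the flat columns elliptic.

**Lemma 5.** *There is an open set $\mathcal U$ of shear flows as above with $(-1,1)\setminus\{0\}\subset h(\mathcal U)\subset(-1,1)$, on which the first harmonic carries more than nine tenths of the energy. For generic $U\in\mathcal U$ there are numbers $J_\delta>0$ such that every matrix $M_l(U,J)=\sum_\delta J_\delta M_{l\delta}(U)$ has distinct real eigenvalues.*

**Proof.** The flat columns lie on the circle $|l|^2=\lfloor K^2\rfloor$, so there are $K^{o(1)}$ of them. Put $t=K^{-1/100}$. Choose a unit vector $e$, from which we measure angles $\vartheta$, so that no flat column is within angle $t$ of the six directions $\pi/6+j\pi/3$. Consider
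$$U=A\cos z\;e+A'\sin z\;e^\perp,\qquad A^2+A'^2=8,\quad 0<|A'|<A .\tag{10}$$
Here $h=-AA'/4$ takes every value in $(-1,1)\setminus\{0\}$. The profile $U\cdot k$ has amplitude $2\sqrt{Q(k)}$, where $Q(k)=|k|^2(1+a\cos2\vartheta)$ and $0<a<1$.

By Lemma 3 there are, up to sign, two drivers with $n_b\sim K^{3/4}$ and angles $\pm\pi/6+O(K^{-2/3})$. Let $b$ be one of them, put $n=n_b$, and let $l$ be flat with $k=l-b\in D$. Up to sign, every flat column occurs in this way for at least one of the two drivers. The parallelogram law gives $l+b\notin D$.

The angle between $l$ and $b$ lies in $[t/2,\pi/3-t/2]$. With absolute constants $c>0$, this gives
$$ctK\le|k|\le(1-ct)K,\qquad |y|\ge ctK^2,\qquad n_k>n .$$
The direction of the chord $k$ satisfies $\cos2\vartheta\le\frac12+o(t)$, and that of $b$ satisfies $\cos2\vartheta=\frac12+o(t)$. Hence $Q(k)\le(1-ct)Q(b)$.

In the $L^2$ norm of the velocity, $L_k$ is a Hermitian operator of norm at most $2\sqrt{Q(k)}$ plus an operator of norm $O(1)$. Also $\mu=2\sqrt{Q(b)}\cos\frac{\pi}{2n+2}$. Therefore $\mathcal S=(\mu+L_k)^{-1}$ satisfies
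$$\|\mathcal S\|=O\big(1/(tK)\big),\qquad \operatorname{Re}\langle\mathcal Sv,v\rangle\ge ct|v|^2/K .$$

By (8), $M_{l\delta}=B(b,\varphi)\,\mathcal S\,B(-b,\varphi)$. Let $v$ be the projection of $\varphi e_z$ onto column $k$, so $|v|=1-o(1)$. Formulas (4) and (6) give three estimates:

- $B(-b,\varphi)$ sends the vertical unit vector to $-yv+O(nK)$.
- It sends the horizontal unit vector to $O(nK)$.
- $B(b,\varphi)$ has norm $O(K^2)$, and its vertical output is $y\langle\cdot,v\rangle$.

So one column of $M_{l\delta}$ is $O(nK^2/t)$, the other is $O(K^3/t)$, and
$$|\operatorname{tr}M_{l\delta}|\ge ct^3K^3,\qquad \det M_{l\delta}=O(K^{23/4}/t^2).$$
The discriminant of this real matrix is therefore positive.

For each of the two drivers, every $M_{l\delta}$ thus either vanishes identically or has distinct real eigenvalues near (10). Take $J_\delta$ for the first driver much larger than for the second, and all remaining $J_\delta$ smaller still.

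Finally, write each Cartesian component of (10) as a multiple of a translate of $2\cos z$, and replace $2\cos z$ by $f_*$. By Lemma 2(a), the resulting flows have the required real spectra. The perturbation is continuous and arbitrarily small on compact arcs of (10), so every value of $h$ is still attained. Let $\mathcal U$ be a small neighborhood of these flows. ∎

Let $\mathcal O$ be the open set of pairs $(U,J)$ at which Lemmas 4 and 5 apply. Define the *frequency shifts* on $\mathcal O$ by $\beta_\alpha=\sum_\delta\beta_{\alpha\delta}J_\delta$ in non-flat columns, and as the eigenvalues of $M_l(U,J)$ in flat ones. They are analytic, and homogeneous of degree one in $J$.

### C. Independence of the frequency shifts

Consider three columns $k$, $b$ and $k'=k+b$, and put $n=n_b$, $n'=n_{k'}$. The triple is *admissible* if $b$ or $-b$ is a driver,
$$n'\ge1,\qquad n>2n',\qquad n_k\ge5n,$$
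and $k'$ is primitive in case $|k|\le2$. Negating a triple preserves admissibility, so we may assume that $b$ is the driver. Note that $y\ne0$ and $|k|\ne|b|$.

**Lemma 6.** *(a) If $\rho(k)\ge10^{-3}K^2$, then $k$ is the first member of an admissible triple with $\rho(k')\le10^{-3}K^2$.*

*(b) If $\rho(k')\le10^{-3}K^2$, there are primitive $b$ and $k=k'-b$ with $n_b=(0.1+o(1))K$ and $|k|=(0.8+o(1))K$. This triple is admissible unless $k'$ is flat.*

*(c) Any two adjacent lattice points of the annulus $0.75K\le|k|\le0.85K$ are first members of admissible triples with the same $k'$.*

**Proof.** For (b), intersect the circles $\rho(b)=10^{-2}K^2$ and $|b-k'|=0.8K$, and apply Lemma 3. For (c), intersect $\rho(b)=10^{-2}K^2$ and $\rho(b+k)=10^{-3}K^2$, and apply Lemma 3 with $v$ the difference of the two points. For (a) with $|k|\ge K/200$, use $\rho(b)=10^{-5}K^2$ and $\rho(b+k)=10^{-6}K^2$.

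If $|k|<K/200$, we may assume $k_1\ge|k_2|$ by symmetry. Take $k'=(a,t)$, where $a\in\{N-1,N-2\}$ and $a-k_1$ is odd. The condition $K/10\le\rho(k')\le K/5$ allows an interval of $t$ of length at least $\sqrt K/50$. By Lemma 3 we can make both $k'$ and $b=k'-k$ primitive. Then
$$1.9K\le\rho(b)-\rho(k')=2k'\cdot k-|k|^2\le K^2/100,$$
which gives admissibility. ∎

Fix an admissible triple and allow $U$ to be complex. Put $f=U\cdot k$ and $g=U\cdot b$; these are independent coordinates. Let $\tilde f$ consist of the harmonics $|d|\le2n'$ of $U\cdot k'=f+g$.

Choose irreducible components $\mathcal X$ of $\{(f,\lambda):\det(\lambda-L_k)=0\}$ and $\mathcal Y$ of $\{(\tilde f,\nu):\det(\nu-L_{k'})=0\}$. Let $\mathcal V$ be the set of $(U,\lambda,\nu,\mu,[\varphi])$ such that
$$(f,\lambda)\in\mathcal X,\qquad(\tilde f,\nu)\in\mathcal Y,\qquad T_b(g)\varphi=\mu\varphi,\qquad\varphi_n\varphi_{-n}\ne0 .$$
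Let $\mathcal Z\subset\mathcal V$ be the resonance $\lambda+\mu=\nu$. Denote the modes belonging to $\lambda$ and $\nu$ by $\alpha$ and $\gamma$, and put
$$\Gamma_{\alpha\gamma}=(\psi_\gamma B_+u_\alpha)(\psi_\alpha B_-u_\gamma).$$

**Lemma 7.** *The varieties $\mathcal V$ and $\mathcal Z$ are irreducible, and $\mathcal Z\neq\mathcal V$. At a generic point of $\mathcal Z$:*

*(a) every non-flat $L_l$ has simple spectrum;*

*(b) if $\omega$ and $\omega+\mu$ are eigenvalues of $L_l$ and $L_{l+b}$ respectively, then $(l,\omega)$ is $(k,\lambda)$ or $(-k',-\nu)$;*

*(c) $\Gamma_{\alpha\gamma}\ne0$.*

**Proof.** *Step 1: irreducibility.* Let $S^d$ be the truncated shift, $(S^d\varphi)_m=\varphi_{m-d}$. Since $\varphi_{-n}\ne0$, the vectors $S^d\varphi$ with $2n'<d\le2n$ span all vectors supported in $m\ge2n'+1-n$. The symmetric statement holds for negative $d$. As $n>2n'$, the two families together span $\mathbb C^{2n+1}$.

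So $T_b(g)\varphi=\mu\varphi$ is a surjective linear system for the harmonics $g_d$ with $|d|>2n'$. Hence $\mathcal V$ is an affine bundle over $\mathcal X\times\mathcal Y\times\mathbb C_\mu\times\{[\varphi]\}$, and $\mathcal Z$ is an affine bundle over $\mathcal X\times\mathcal Y\times\{[\varphi]\}$. Both are irreducible. On $\mathcal Z$, the data $(f,\lambda)$, $(\tilde f,\nu)$, $[\varphi]$ and $g_{2n+1}$ can be prescribed independently.

*Step 2: curves in $\mathcal Z$.* Let $U$ have degree one. Then $Q(l)=(U_1\cdot l)(U_{-1}\cdot l)$ is an arbitrary complex quadratic form. The eigenvalues of $L_l$ are $a\sqrt{Q(l)}$, with $a$ in a finite set $\Sigma_l=-\Sigma_l$.

The polynomial defining $\mathcal X$ is homogeneous and translation invariant. On these flows it is therefore a product of factors $\lambda$ and $\lambda^2-\kappa^2Q(k)$.

If $|k|>2$, some $\kappa\neq0$ occurs. Indeed, zero is a simple eigenvalue of each of $T_k$ and $R_k$ at $2\cos z$. So otherwise the polynomial would have degree one, and hence equal $\lambda$, contrary to Lemma 2(c). Fix an occurring $\kappa$, nonzero if $|k|>2$. In the same way fix $\kappa'\ne0$ for $\mathcal Y$.

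For each of the $n$ positive eigenvalues $\kappa_0$ of $T_b(2\cos z)$, and each $t\in\mathbb C$, there is a point of $\mathcal Z$ with
$$Q(b)=1,\quad Q(k)=t^2,\quad Q(k')=\frac{(\kappa_0+\kappa t)^2}{\kappa'^2},\quad\lambda=\kappa t,\quad\mu=\kappa_0 .\tag{11}$$
In particular, $\mu$ is generically a simple eigenvalue of $T_b$ on $\mathcal Z$.

*Step 3: proof of (a).* Near a generic point, $\mathcal Z$ is the hypersurface $\lambda(f)+\mu(g)=\nu(\tilde f)$ in the space of shear flows. Let $\partial_d$ denote differentiation in the $d$th coefficient of a profile. The left eigenvector of the Toeplitz matrix $T_b$ is $(\varphi_{-m})$, so
$$\partial_{2n}\mu=\varphi_{-n}^2\Big/\sum_m\varphi_m\varphi_{-m},\qquad\partial_{2n}\nu=0 .$$
In particular the hypersurface is smooth.

The discriminant of $L_l$ is a nonzero polynomial in $U\cdot l$. If it vanished on $\mathcal Z$, every direction $l^\perp e^{idz}$ would be tangent to $\mathcal Z$. That is,
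$$(l\times k)\,\partial_d\lambda+(l\times b)\,\partial_d\mu=(l\times k')\,\partial_d\nu .$$
Take $d=2n$ and vary $\varphi$. This gives $l\times b=0$, and then $\partial_d\lambda=\partial_d\nu$ for all $d$. The two sides depend on independent variables, so $\nu$ is linear in $\tilde f$. Translation invariance gives $\nu=0$, contradicting $\kappa'\ne0$.

*Step 4: proof of (b).* For $l=k$, a second resonant pair $(\lambda_1,\nu_1)$ would satisfy $\lambda_1-\lambda=\nu_1-\nu\ne0$. Scaling $(\tilde f,\nu)$ with $f$ fixed destroys this relation. The case $l=-k'$ is symmetric.

Suppose some other $l$ is resonant throughout $\mathcal Z$. For each $\kappa_0$ there are then $a\in\Sigma_l$ and $a'\in\Sigma_{l+b}$ such that, identically along (11),
$$a'\sqrt{Q(l+b)}-a\sqrt{Q(l)}=\kappa_0 .$$
Squaring shows that both terms on the left are polynomials in $t$.

Write $l=p_1k+p_2k'$, so that $l+b$ has coordinates $(p_1-1,p_2+1)$. Since $l$ and $l+b$ are both columns, $l$ is not parallel to $b$, and $\sigma=p_1+p_2\ne0$. We have
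$$Q(l)=\sigma\big(p_1Q(k)+p_2Q(k')\big)-p_1p_2 .$$
As a polynomial of degree at most two in $t$, this has discriminant
$$4\sigma p_1p_2\,(p_1\kappa'^2+p_2\kappa^2-\sigma\kappa_0^2)/\kappa'^2 .$$
Choose $\kappa_0$ so that the last bracket is nonzero for both $l$ and $l+b$. This excludes at most two values. Then $a\ne0$ implies $p_1p_2=0$, and $a'\ne0$ implies $(p_1-1)(p_2+1)=0$.

If both $a$ and $a'$ are nonzero, we get $l=k$ or $l=-k'$. Otherwise, by the symmetry $l\mapsto-l-b$, we may assume $a'=0$ and $a\ne0$. Then $Q(l)$ is constant, which forces $p_1=0$ and $\kappa=0$. So $|k|\le2$, the vector $k'$ is primitive, and $l=k'$. But $|k'+b|^2=2|k'|^2+2|b|^2-|k|^2>K^2$, a contradiction.

*Step 5: proof of (c).* By irreducibility, it suffices to show that neither factor of $\Gamma_{\alpha\gamma}$ vanishes identically.

Put $d=2n+1$ and $G=\operatorname{diag}\,(s+m^2)^{-1}$. Since $k\times U=((b\cdot k)f-sg)/y$, the derivative $\partial C_k/\partial g_d$ is a nonzero multiple of $S^dG$. Define vectors $v$ and $v^*$, depending only on $(f,\lambda)$, as follows.

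- If $\lambda$ belongs to $R_k$, then $u_\alpha=(q,(\lambda-T_k)^{-1}C_kq)$ and $\psi_\alpha=(\psi^q,0)$. Put $v=(\lambda-T_k)^{-1}S^dGq$ and $v^*=\psi^q$.
- If $\lambda$ belongs to $T_k$, then $u_\alpha=(0,\eta)$ and $\psi_\alpha=(\psi^\eta C_k(\lambda-R_k)^{-1},\psi^\eta)$. Put $v=\eta$ and $v^*=\psi^\eta S^dG(\lambda-R_k)^{-1}$.

The coefficient $g_d$ affects neither $\varphi$ nor $L_{k'}$. Differentiate in $g_d$ where it occurs. Identical vanishing of the first or second factor then implies, respectively,
$$\psi_\gamma B_+(0,v)=0\qquad\text{or}\qquad(v^*,0)B_-u_\gamma=0,\tag{12}$$
for all $\varphi$, whenever $L_k$ and $L_{k'}$ have simple spectrum.

Fix a generic $f$ of degree $j_k\le3$. We claim that neither $v$ nor $v^*$ vanishes on twelve consecutive sites in $[-2n,2n]$. By the choice of $j_k$, we have $s+m^2\ne j_k^2$ for all $m$. So all entries on the two outermost diagonals of the band matrices $T_k$ and $R_k$ are nonzero. Their right and left eigenvectors therefore cannot vanish on six consecutive sites. For the two vectors defined by resolvents, multiply by $\lambda-T_k$ or $\lambda-R_k$. Twelve consecutive zeros would give six consecutive zeros of $q$ or $\psi^\eta$, at sites $|m|\le4n+1\le n_k$. This proves the claim.

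Now multiply a generic $(\tilde f,\nu)$ by a factor tending to infinity. The vectors $u_\gamma,\psi_\gamma$ converge to those of $L_{k'}$ at $f=0$, and (12) holds for these limits. Translating $\tilde f$ by $\theta$ multiplies their components at site $m'$ by $e^{\pm im'\theta}$. Hence (12) holds for each site $m'$ separately.

In the first case, (6) gives
$$\big(2ym'\psi^q_{\gamma,m'}+(s-|b|^2)\psi^\eta_{\gamma,m'}\big)\,v_{m'-p}=0\qquad(|p|\le n).$$
For generic $\tilde f$, the bracket is nonzero for some $m'$:

- If $\nu$ belongs to $T_{k'}$, take $m'=0$. By Lemma 2(b), $\mathcal Y$ contains the Perron eigenvalue at $2\cos z$, whose eigenvector is positive.
- If $\nu$ belongs to $R_{k'}$, then $\psi_\gamma^\eta=0$. The vector $\psi_\gamma^q$ is not supported at $0$, because row $0$ of $R_{k'}$ has a nonzero off-diagonal entry.

So $v$ has $2n+1$ consecutive zeros, contrary to the claim.

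In the second case, choose a site $m'$ at which $u_\gamma$ has velocity $(u_h,w)\ne0$. By (5),
$$v^*_m\,\big[sw+2m\,b\cdot u_h-m(m-2m')w\big]=0\qquad(|m-m'|\le n).$$
The bracket is a nonzero polynomial in $m$ of degree at most two, because $w=0$ implies $b\cdot u_h\neq0$. Since $n\ge20$, the vector $v^*$ has twelve consecutive zeros. This again contradicts the claim. ∎

**Lemma 8.** *The $n_*$ functions $\beta_\alpha(U,J)$ are linearly independent on every nonempty open subset of $\mathcal O$.*

**Proof.** Suppose $\sum r_\alpha\beta_\alpha\equiv0$, and put $r_{\bar\alpha}=-r_\alpha$. Take the product of the left side over all orderings of the eigenvalues in the flat columns. This product is a polynomial in $J$, so it vanishes for all $J$.

Set one $J_\delta$ equal to 1 and the others to 0. By (8), for some ordering of the eigenvalues $m_{l1},m_{l2}$ of each $M_{l\delta}$,
$$\frac12\sum_{l,\,l+b\in D}\ \sum_{\alpha\in l,\ \gamma\in l+b}\frac{(r_\alpha-r_\gamma)\,\Gamma_{\alpha\gamma}}{\omega_\alpha+\mu-\omega_\gamma}+\sum_{l\text{ flat, chosen}}(r_{l1}m_{l1}+r_{l2}m_{l2})=0 .\tag{13}$$
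In the first sum, $r$ is read as zero on flat columns. Since the product over orderings is meromorphic, this statement persists along complex paths on which all non-flat spectra stay simple.

*Non-flat columns.* Take an admissible triple and any modes $\alpha\in k$, $\gamma\in k'$. They determine components $\mathcal X,\mathcal Y$ and a point of $\mathcal V$. The part of $\mathcal V$ with simple spectra is connected, by irreducibility. Continue (13) in it to a generic point of $\mathcal Z$.

By Lemma 7(a) and (b), all terms stay bounded there except those of $(\alpha,\gamma)$ and $(\bar\gamma,\bar\alpha)$. These two terms are equal, because $L_{-l}=-L_l$ and (5) is unchanged when all wavevectors are negated. Lemma 7(c) gives $r_\alpha=r_\gamma$.

So $r$ takes one value on both columns $k$ and $k'$ of any admissible triple. By Lemma 6(c), it is constant on the annulus, whose lattice points are connected. Being odd, it is zero there. Parts (b) and (a) of Lemma 6 then give $r=0$ on every non-flat column.

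*Flat columns.* Fix a flat column $k'$, take $b,k$ from Lemma 6(b), and put $M=M_{k'\delta}$. We first show that $\operatorname{tr}M$ and $\det M$ are not identically zero.

Deform $g$ linearly from $2\cos z$ to $2\cos2nz$. The largest eigenvalue of $T_b$ stays simple and positive. At the endpoint $\mu=1$, and we scale $\varphi=e^{inz}+e^{-inz}$. At $f=0$ we have $L_k^2=0$, so $M=B(b,\varphi)(1-L_k)B(-b,\varphi)$. By (5), at the sites $p=\pm n$ the operator $B(-b,\varphi)$ produces
$$\begin{aligned}
w_p&=\frac{2y^2p}{s'(s+n^2)},&\eta_p&=-\frac{y(s'-|b|^2)}{s'}&&\text{from }(w,\eta)=(0,1),\\
w_p&=-y\frac{s-n^2}{s+n^2},&\eta_p&=-p\,k\cdot b&&\text{from }(w,\eta)=(1,0).
\end{aligned}$$
The operator $1-L_k$ adds $2ps\,w_{-p}/y$ to $\eta_p$. Then $B(b,\varphi)$ returns
$$w=y\sum_pw_p,\qquad \eta=\frac1s\sum_p\big[y(s-|b|^2)\eta_p-p(2y^2+s'k\cdot b)w_p\big].$$
Thus $M$ is diagonal, with entries $m_w=-2y^2(s-n^2)/(s+n^2)$ and
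$$m_\eta=-\frac{2y^2}{ss'}\Big[(s-|b|^2)(s'-|b|^2)+2n^2\,\frac{2s(s-|b|^2)+2y^2+s'k\cdot b}{s+n^2}\Big].$$
As $K\to\infty$, we have $(s,|b|^2,s',n^2)/K^2\to(0.64,0.99,1,0.01)$, and so $m_\eta/m_w\to1/105$. Hence the trace and determinant are nonzero.

Now fix a generic $g$ for which (13) holds, with all $g_d\ne0$, and vary only $f$. The rational functions $\operatorname{tr}M$ and $\det M$ are nonzero. Put $P_l(f)=\det(\mu+L_l)$. We use three facts:

- The denominator $P_k$ of $M$ is squarefree, by Lemma 2(b) and homogeneity.
- $P_k\det M$ is a polynomial, by the Schur complement formula.
- $M\to0$ as $f\to\infty$ along generic rays, by Lemma 2(c).

Any other flat column contributing to (13) can be written, up to sign, as $l+b$ with $l\in D$. Its matrix has denominator $P_l$. Here $l$ is not parallel to $b$. It is not parallel to $k$ either, because $k$ is primitive, $|k|>K/2$ and $b-k\notin D$. So $U\cdot l=a(f-a'g)$ with $aa'\ne0$.

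We claim that $P_l$ and $P_k$ are coprime. Write $\tau_\theta$ for translation in $z$. Each irreducible factor of $P_k$ is invariant under $f\mapsto\tau_\theta f$. Each irreducible factor of $P_l$ is invariant under $f\mapsto a'g+\tau_\theta(f-a'g)$. A common factor is thus invariant under adding $a'(g-\tau_\theta g)$. These vectors span all profiles, so the factor is constant.

Regard the eigenvalues as elements of an algebraic closure of $\mathbb C(f)$. One ordering makes (13) hold identically. Let $F=r_1m_1+r_2m_2$ be the term of $k'$. It is integral over $\mathbb C[f][1/P_k]$. By (13), it is also integral over $\mathbb C[f][1/\prod P_l]$. By coprimality, its minimal polynomial has coefficients in $\mathbb C[f]$. The non-leading coefficients tend to zero along generic rays, so $F=0$.

If $r_1\ne r_2$, both eigenvalues are constant multiples of $\operatorname{tr}M$. Then $\det M=c(\operatorname{tr}M)^2$ with $c\ne0$. Since $\det M$ has only simple poles, $\operatorname{tr}M$ is a polynomial. It tends to zero, so it vanishes, a contradiction. Hence $r_1=r_2$, and $F=r_1\operatorname{tr}M=0$ gives $r_1=r_2=0$. ∎

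### D. Second coordinate transformation

Put $J_\delta=|\zeta_\delta|^2/\epsilon^2$. In each flat column, diagonalize $M_l(U,J)$ by a real matrix depending analytically on $(U,J)$. Then set
$$\zeta_\delta=\epsilon\sqrt{J_\delta}\,e^{-i\theta_\delta},\qquad \zeta_\alpha=\epsilon^3\sqrt{J'_\alpha}\,e^{-i\theta_\alpha}\quad(\alpha\text{ passive}),\qquad I=(U,J,J').$$
The reversing involution is now $\theta\mapsto-\theta$.

Say that a vector field has *order $j$* if its components along $\theta,J',J,U$ are respectively
$$O(\epsilon^j),\quad O(\epsilon^j),\quad O(\epsilon^{j+1}),\quad O(\epsilon^{j+3}).$$
By (7), the system is $(\omega+\epsilon^2\beta)\cdot\partial_\theta$ plus a field of order 3. The time derivative of the diagonalizing matrices contributes only order 4. The field is analytic in $\epsilon$, and its Taylor coefficients are trigonometric polynomials in $\theta$.

**Lemma 9.** *Fix $L$. Almost every point of $\mathcal O\times\{J'>0\}$ is the center of a closed ball $\mathcal B$ with the following property. For small $\epsilon$, an analytic transformation, $O(\epsilon)$-close to the identity and commuting with $\theta\mapsto-\theta$, reduces the system to*
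$$\dot\theta=\Omega(I,\epsilon)+O(\epsilon^{2L}),\qquad\dot I=O(\epsilon^{2L}),\qquad\Omega=\omega+\epsilon^2\beta+O(\epsilon^3).\tag{14}$$
*The estimates hold on a complex neighborhood of $\mathbb T^{n_*}\times\mathcal B$ independent of $\epsilon$.*

**Proof.** Suppose the field is $\Omega\cdot\partial_\theta+P$, with $\Omega$ as in (14) and $P$ of order $j\ge3$. Let $P^0$ be the leading Taylor part of $P$, of order exactly $j$. It has finitely many harmonics $r$.

For each $r\ne0$, either $r\cdot\omega\not\equiv0$, or $r\cdot\omega\equiv0$ and $r\cdot\beta\not\equiv0$ by Lemma 8. Near a generic point, $r\cdot\Omega$ is therefore a nonvanishing analytic function of $(I,\epsilon)$ times $1$ or $\epsilon^2$. So
$$W=\sum_{r\ne0}\frac{P^0_r\,e^{ir\cdot\theta}}{i\,r\cdot\Omega}$$
is analytic in $\epsilon$ and has order $j-2$. Its time-one map removes the oscillating part of $P^0$.

The term $(\partial_I\Omega\,W_I)\cdot\partial_\theta$ has order $j+1$, because the derivatives of $\Omega$ in $U,J,J'$ are $O(1),O(\epsilon^2),O(\epsilon^3)$. Orders add under brackets, so all other new terms have order at least $2j-2\ge j+1$. By reversibility the mean of $P^0$ has no $I$ component, and we absorb it into $\Omega$. Finitely many steps give (14). ∎

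### E. Infinite sequence of coordinate transformations

The next lemma is a standard form of the reversible KAM theorem with parameters [11, 12]. We include a proof, following the scheme of [19], because we need its polynomial dependence on the Diophantine constant.

**Lemma 10.** *Fix $\sigma>0$, $\tau>n_*$, an integer $j\ge2$, and a bound for $\|\Omega\|_{C^j(\mathcal B)}$. Consider fields $\Omega(\xi)\cdot\partial_\theta+P(\theta,v;\xi)$, $\xi\in\mathcal B$, reversed by $\theta\mapsto-\theta$. Assume that $P$ and its $\xi$-derivatives through order $j$ are real analytic and bounded by $\gamma^{10(j+1)}$ on $|\operatorname{Im}\theta|,|v|<\sigma$.*

*For small $\gamma$ there are a map $\Omega_\infty(\xi)$, within $\gamma$ of $\Omega$ in $C^j$, and a map $\Psi(\theta,\xi)$, within $\gamma$ of $(\theta,0)$ in $C^1$, with the following property. Whenever*
$$|r\cdot\Omega_\infty(\xi)|\ge2\gamma|r|^{-\tau}\qquad\text{for all }r\in\mathbb Z^{n_*}\setminus\{0\},\tag{15}$$
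*$\Psi(\cdot,\xi)$ parametrizes an analytic invariant torus with frequency $\Omega_\infty(\xi)$.*

**Proof.** Put
$$e_0=\gamma^{10(j+1)},\qquad e_{i+1}=e_i^{5/4},\qquad\sigma_i=\tfrac\sigma2(1+2^{-i}),\qquad\Lambda_i=e_i^{-1/(2\tau+2)} .$$
Norms include $j$ derivatives in $\xi$. Suppose $\|P_i\|\le e_i$ on $|\operatorname{Im}\theta|<\sigma_i$, $|v|<\sigma$. Split $P_i=\bar P+P^\le+P^>$ into its mean, its harmonics $0<|r|\le\Lambda_i$, and the rest. By reversibility, $\bar P=F(v)\cdot\partial_\theta$.

Let $\chi$ be smooth and even, equal to 0 on $[-\frac12,\frac12]$ and to 1 outside $(-1,1)$. Define $\Omega_{i+1}=\Omega_i+F(0)$ and
$$W=\sum_{0<|r|\le\Lambda_i}\chi\Big(\frac{|r|^\tau\,r\cdot\Omega_i}{\gamma}\Big)\frac{P_{i,r}\,e^{\mathrm ir\cdot\theta}}{\mathrm i\,r\cdot\Omega_i}.$$
Fourier decay gives $\|W\|\le C^{i+1}\gamma^{-j-1}e_i\le C^{i+1}e_i^{9/10}$ on an intermediate strip. Let $\Phi^t$ be the flow of $W$, and define for every $\xi$
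$$P^*=(F(v)-F(0))\cdot\partial_\theta+P^>+\int_0^1(\Phi^t)^*\big[W,\,P_i-(1-t)P^\le\big]\,dt .$$
Where all cutoffs equal 1, the map $\Phi^1$ transforms the field into $\Omega_{i+1}\cdot\partial_\theta+P^*$.

On $|\operatorname{Im}\theta|<\sigma_{i+1}$, $|v|<\sigma/2$, the tail $P^>$ is at most $e_i^2$. By Cauchy's estimates the integral is at most $C^{i+1}e_i^{19/10}$. Substitute $v=e_i^{1/2}v'$ in $P^*$ and call the result $P_{i+1}$. It is reversible, and for small $\gamma$
$$\|P_{i+1}\|\le C^{i+1}e_i^{7/5}\le e_{i+1}.$$

The $\Omega_i$ converge in $C^j$. The composed transformations, restricted to $v=0$, converge in $C^1$ and uniformly on $|\operatorname{Im}\theta|<\sigma/2$. Their limits $\Omega_\infty$ and $\Psi$ satisfy the stated bounds.

Finally, $|\Omega_\infty-\Omega_i|\le2e_i$ and $2e_i\Lambda_i^{\tau+1}\le\gamma$. So (15) makes every cutoff equal to 1 at every step. Since $P_i\to0$, the limit torus is invariant. ∎

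**Proof of Theorem 1.** Fix a point of $\mathcal O\times\{J'>0\}$. By Lemma 8 and analyticity, there are $\ell\ge1$, $c>0$ and a neighborhood of the point on which
$$\max_{|a|<\ell}|\partial^a(r\cdot\beta)|\ge c|r|\qquad(r\in\mathbb R^{n_*}).$$
Put $j=\ell+1$, $\tau=\ell(n_*+1)$ and $\gamma=\epsilon^{4\ell+3}$, and choose $L>10(j+1)(4\ell+3)$. Take any ball $\mathcal B$ from Lemma 9 in this neighborhood. Substituting $I=\xi+\epsilon^Lv$ in (14) gives a perturbation of size $O(\epsilon^L)$, so Lemma 10 applies.

Since $\omega$ is independent of $J$ and $\beta$ is homogeneous in $J$,
$$J\cdot\partial_J(r\cdot\Omega_\infty)=\epsilon^2\,r\cdot\beta+O(\epsilon^3|r|)\quad\text{in }C^{\ell-1}.$$
So at each point some derivative of $r\cdot\Omega_\infty/|r|$, of order between 1 and $\ell$, has modulus at least $c\epsilon^2$. The derivatives through order $\ell+1$ are bounded.

Cut $\mathcal B$ into cubes of side a small multiple of $\epsilon^2$. On each cube, one fixed directional derivative of order at most $\ell$ has modulus at least $c\epsilon^2$. We use the elementary sublevel estimate (see [13]): if $|F^{(p)}|\ge a$ on an interval, then $\{|F|\le t\}$ has length at most $C_p(t/a)^{1/p}$. It shows that the set where (15) fails has measure at most
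$$C\epsilon^{-2}\sum_{r\ne0}\big(\gamma\epsilon^{-2}|r|^{-\tau}\big)^{1/\ell}=O(\epsilon^2).$$

The map $(\theta,\xi)\mapsto(\Psi_\theta,\xi+\epsilon^L\Psi_v)$ is $C^1$-close to the identity. Hence the invariant tori fill all of $\mathbb T^{n_*}\times\mathcal B$ except a set whose measure tends to zero with $\epsilon$.

Countably many such balls cover almost all of $\mathcal O\times\{J'>0\}$. For each ball take a sequence of sufficiently small $\epsilon$ tending to zero. Let $\mathcal K$ be the cone over all the resulting tori. It is invariant because (1) is homogeneous. Property (a) holds by construction, and (b) follows from Lemma 5.

Let $\mathcal N$ be the set of $h\in(-1,1)$ with $\mathsf m_{E,h}(\mathcal K)=0$. By scaling it does not depend on $E$. Suppose that it has positive measure. The function $h$ is a submersion on $\mathcal U$, and its image contains $(-1,1)\setminus\{0\}$. So $\{h(U)\in\mathcal N\}$ has positive measure in one of the balls $\mathcal B$.

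In the coordinates of (14), $h=h(U)+O(\epsilon)$ in $C^1$. Therefore the measure of $\{h\in\mathcal N\}$ in $\mathbb T^{n_*}\times\mathcal B$ stays bounded below as $\epsilon\to0$. This set then meets $\mathcal K$ in positive Lebesgue measure, contradicting the definition of $\mathcal N$. This proves (c). ∎

## IV. Application to absolute equilibrium

Let $\mathcal E_j(u)$ be the fraction of the energy carried by the two unit wavevectors along the $j$th axis.

**Corollary 11.** *Let $K\ge K_0$. For almost every $h\in(-1,1)$ and every $E>0$, the flow (1) is not ergodic for $\mathsf m_{E,h}$, even modulo the isometries of the torus that preserve the level set. The microcanonical mean of $\mathcal E_3$ is at most $1/3$, but $\mathcal E_3>9/10$ for all time on a set of positive measure. These level sets make up a fraction $1-O(1/K)$ of each energy sphere.*

**Proof.** Cyclic permutation of the axes preserves $\mathsf m_{E,h}$. So the three $\mathcal E_j$ have the same mean, which is at most $1/3$.

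Consider the points whose entire orbit satisfies $\max_j\mathcal E_j>9/10$. This set is invariant under the flow and the isometries, and it has positive measure by Theorem 1. Its complement contains a nonempty open subset of the level set. Indeed, a combination of curl eigenfields with eigenvalues $2$ and $-2$ realizes the given $(E,h)$ and has all $\mathcal E_j=0$.

For the last statement, curl has trace zero and norm at most $K$ on $V_K$. On an energy sphere, $h$ thus has mean zero and variance at most $2K^2/\dim V_K=O(1/K)$. Apply Chebyshev's inequality. ∎

## V. Conclusions

For every large spherical cutoff, a set of initial data of positive measure for the three dimensional truncated Euler equations never thermalizes. The failure of ergodicity occurs on level sets that fill almost all of each energy sphere as $K\to\infty$.

We have not computed $K_0$, and we give no lower bound for the measure of the tori within a level set. That measure may be extremely small, so the result is compatible with the thermalization seen in simulations. The theorem does not decide any single prescribed level, such as $H=0$. The proof of nondegeneracy uses two independent shear profiles and columns of very different heights, so it does not cover cubic cutoffs or the two dimensional equations.
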